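\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\val}[1]{\langle#1\rangle}

\begin{document}

\title[Planar functions in characteristic two are quadratic]{Planar functions in characteristic two are quadratic, and the classification of planar monomials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Planar functions in characteristic two describe the abelian relative difference sets with parameters $(2^n,2^n,2^n,1)$ and the associated projective planes. We prove that every such function has algebraic degree at most two, so that all these planes are coordinatised by commutative semifields. We then determine all planar monomials $cx^t$ over all fields $\F_{2^n}$. In particular, this proves the conjecture of Schmidt and Zhou on planar exponents. The proofs use congruences for character sums and an analysis of carries in binary addition.
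\end{abstract}

\maketitle

\section{Introduction}

For odd $q$, a function $f$ on $\F_q$ is called planar if all of its difference maps $x\mapsto f(x+\epsilon)-f(x)$ with $\epsilon\ne0$ are bijective. Dembowski and Ostrom~\cite{DO} used such functions to build projective planes. In characteristic two, the same role is played by the following notion due to Zhou~\cite{Zho} (some authors use the term \emph{pseudo-planar}).

\begin{definition}
We call $f:\F_{2^n}\to\F_{2^n}$ \emph{planar} if, for all $\epsilon\in\F_{2^n}^*$, the map
\[
x\mapsto f(x+\epsilon)+f(x)+\epsilon x
\]
is bijective. If $0<t<2^n$ and $x\mapsto cx^t$ is planar for some $c\in\F_{2^n}^*$, then $t$ is a \emph{planar exponent} of $\F_{2^n}$.
\end{definition}

Schmidt and Zhou~\cite{SchZho} proved that no odd $t>1$ is a planar exponent of infinitely many fields. They conjectured~\cite[Conjecture~3.2]{SchZho} that every planar exponent of every field $\F_{2^n}$ appears in Table~\ref{tab:monomials}, in which $\Tr_k$ is the absolute trace of $\F_{2^k}$.

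\begin{table}[ht]
\centering
\caption{The planar monomials $cx^t$ on $\F_{2^n}$.}
\label{tab:monomials}
\begin{tabular}{c|c|c|c}
\hline
Exponent $t$ & Field & Coefficient $c$ & Planarity\\\hline\hline
$2^k$ & any $n$ & arbitrary & trivial\\
$2^k+1$ & $n=2k$ & $\Tr_k(c^{2^k+1})=0$ & \cite{SchZho}, \cite{SchZie}\\
$4^k(4^k+1)$ & $n=6k$ & $c^{(16^k+4^k+1)/3}$ has order $3$ & \cite{SchZie}\\\hline
\end{tabular}
\end{table}

M\"uller and Zieve~\cite{MulZie} proved the conjecture for $t\le 2^{n/4}$, and Bartoli and Schmidt~\cite{BarSch} extended this result to polynomials of degree at most $2^{n/4}$. Scherr and Zieve~\cite{SchZie} settled the exponents $1+2^j$, and verified the conjecture by computer for $n\le14$ and, for exponents of the form $2^i+2^j$, for $n\le50$. Our main result is the full conjecture, together with a determination of the coefficients.

\begin{theorem}
\label{thm:monomials}
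Let $0<t<2^n$ and $c\in\F_{2^n}^*$. Then $x\mapsto cx^t$ is planar on $\F_{2^n}$ if and only if $(t,n,c)$ is as in Table~\ref{tab:monomials}.
\end{theorem}

Thus an integer that is not a power of $2$ is a planar exponent of at most one field. The first step in the proof is not restricted to monomials. Call a function on $\F_{2^n}$ \emph{quadratic} if its algebraic degree is at most two, that is, if it has the form
\[
x\mapsto\sum_{0\le i<j<n}c_{ij}x^{2^i+2^j}+\sum_{0\le i<n}b_ix^{2^i}+b.
\]
It has been noted repeatedly that all known planar functions in characteristic two are quadratic (see~\cite{SchZie} and~\cite{Qu}, for example). We show that there are no others.

\begin{theorem}
\label{thm:quadratic}
Every planar function on $\F_{2^n}$ is quadratic.
\end{theorem}

This is the analogue in characteristic two of the Dembowski--Ostrom conjecture, which fails in characteristic three~\cite{CouMat}. It has the following geometric consequence.

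\begin{corollary}
\label{cor:planes}
Let $q$ be even. The projective plane associated with a relative difference set with parameters $(q,q,q,1)$ in an abelian group can be coordinatised by a commutative semifield.
\end{corollary}

The papers~\cite{SchZho}, \cite{MulZie}, and~\cite{BarSch} rely on Weil's bound, which is the reason for their restrictions on the degree. We use no algebraic geometry. Theorem~\ref{thm:quadratic} is deduced from the divisibility of character sums. This idea goes back to the degree bound of Rothaus~\cite{Rot} for bent functions, and Beierle and Beyne~\cite{BeiBey} used it to bound the algebraic degree of planar functions in odd characteristic. Congruences for character values were also used recently by Low and Schmidt~\cite{LowSch} to classify abelian direct product difference sets. For quadratic monomials we start from a symmetric Dickson determinant, as did Qu~\cite{Qu}. We isolate a single Fourier coefficient of this determinant and are led to a problem on binary expansions, which we solve completely.

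\section{Relative difference sets and finite geometries}
\label{sec:rds}

\subsection{Background}

Let $N$ be a subgroup of order $q$ of an abelian group $G$ of order $q^2$. A $q$-subset $D$ of $G$ is a \emph{relative difference set} with parameters $(q,q,q,1)$ if each element of $G\setminus N$ is a difference of two elements of $D$ in exactly one way. Then $D$ is a transversal of $N$, and each character $\chi$ of $G$ that is not principal on $N$ satisfies
\begin{equation}
\abs{\chi(D)}^2=q,\quad\text{where $\chi(D)=\sum_{z\in D}\chi(z)$}   \label{eqn:char}
\end{equation}
(see~\cite[Ch.~1]{Pot}). The translates of $D$ and the cosets of $N$ are the lines of an affine plane with point set $G$, whose projective completion is the plane associated with $D$~\cite{GanSpe}. If $q$ is even, then $G\cong\Z_4^n$ and $N=2G$, where $q=2^n$~\cite{Gan},~\cite{Jun}.

As in~\cite[\S~2.1]{SchZho}, we regard $\Z_4^n$ as the additive group of the Galois ring $R_n$ and identify its Teichm\"uller set $\Gamma$ with $R_n/2R_n=\F_{2^n}$. Each element of $R_n$ is $x+2\sqrt{y}$ for a unique pair $(x,y)\in\Gamma\times\Gamma$. In terms of these pairs and of the field operations, addition in $R_n$ reads
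\begin{equation}
(x,y)+(x',y')=(x+x',\,y+y'+xx').   \label{eqn:addition}
\end{equation}
The transversals of $2R_n$ are the sets
\[
D_f=\{x+2\sqrt{f(x)}:x\in\Gamma\},
\]
where $f$ is a function on $\F_{2^n}$. By~\cite[Theorem~2.1]{SchZho}, $D_f$ is a relative difference set if and only if $f$ is planar. In particular, $D_0=\Gamma$ is a relative difference set.

\subsection{Proofs of Theorem~\ref{thm:quadratic} and Corollary~\ref{cor:planes}}

Let $\omega$ be a primitive complex fourth root of unity and put $\pi=1-\omega$. Then $\pi$ is, up to units, the only prime of $\Z[\omega]$ dividing $2$, and $\pi^4=-4$.

\begin{lemma}
\label{lem:congruence}
Let $f$ be planar and let $\Phi:R_n\to\Z[\omega]$ be such that $\pi^n\Phi$ is a $\Z[\omega]$-linear combination of additive characters of $R_n$. Then
\[
\sum_{z\in D_f}\Phi(z)\equiv\sum_{z\in D_0}\Phi(z)\pmod\pi.
\]
\end{lemma}
\begin{proof}
It suffices to show that $\chi(D_f)\equiv\chi(D_0)\pmod{\pi^{n+1}}$ for all characters $\chi$. If $\chi$ is principal on $2R_n$, then the two sides are equal. Otherwise, by~\eqref{eqn:char}, each side is $\pi^n$ times a unit of $\Z[\omega]$, and every unit is congruent to $1$ modulo $\pi$.
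\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
Let $f$ be planar. We may assume that $n\ge3$. Fix a $\Z_4$-basis of $R_n$ and let $z_1,\dots,z_n\in\Z_4$ be the coordinates of $z\in R_n$. For $x\in\Gamma$, the residues $\bar x_j$ of $x_j$ modulo $2$ form a system of $\F_2$-linear coordinates on $\F_{2^n}$. Let $y_j(x)\in\F_2$ be the coordinates of $\sqrt{f(x)}$ in this system.

Define $g,h:\Z_4\to\Z[\omega]$ by
\[
g(u)=\frac{1-\omega^u}{\pi},\qquad h(u)=\frac{2-(1-\omega)\omega^u-(1+\omega)\omega^{-u}}{4}.
\]
Then $g(u)\equiv u\pmod\pi$, and $h$ takes the values $0,0,1,1$ at $0,1,2,3$. Both $\pi g$ and $\pi^3h$ are $\Z[\omega]$-linear combinations of characters of $\Z_4$. Hence, for each index $\ell$ and each subset $J$ of $\{1,\dots,n\}$ with $\abs{J}\le n-3$, Lemma~\ref{lem:congruence} applies to
\[
\Phi(z)=h(z_\ell)\prod_{j\in J}g(z_j).
\]
For $z=x+2\sqrt{f(x)}$, we have $g(z_j)\equiv g(x_j)\equiv\bar x_j$ and $h(z_\ell)\equiv h(x_\ell)+y_\ell(x)$ modulo $\pi$. We therefore obtain the identity
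\[
\sum_{x\in\F_{2^n}}y_\ell(x)\prod_{j\in J}\bar x_j=0
\]
in $\F_2$. So $y_\ell$ is orthogonal to the Reed--Muller code of order $n-3$, whose dual is the Reed--Muller code of order $2$~\cite[Ch.~13]{MacSlo}. Thus all coordinates of $\sqrt f$ have degree at most $2$. Since squaring is $\F_2$-linear, $f$ is quadratic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:planes}]
We may assume that the relative difference set is $D_f$ for a planar function $f$. By Theorem~\ref{thm:quadratic}, the commutative product
\begin{equation}
x*y=xy+f(x+y)+f(x)+f(y)+f(0)   \label{eqn:product}
\end{equation}
is biadditive, and it has no zero divisors since $f$ is planar. It thus defines a commutative presemifield, which is isotopic to a commutative semifield. By~\eqref{eqn:addition}, the translates of $D_f$ are the sets $\{(x,f(x)+x*a+b):x\in\F_{2^n}\}$ with $a,b\in\F_{2^n}$. The bijection $(x,y)\mapsto(x,y+f(x))$ maps them to the lines $y=x*a+b$ and fixes the cosets of $2R_n$, which are the vertical lines.
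\end{proof}

\section{Planar monomial functions}
\label{sec:monomials}

In view of Theorem~\ref{thm:quadratic}, it remains to study
\[
f(x)=cx^t,\quad\text{where $t=2^i+2^j$, $0\le i<j<n$, and $c\in\F_{2^n}^*$}.
\]
Put $e=\gcd(j-i,n)$. Let $U$ be the group of $(2^e-1)$-th powers in $\F_{2^n}^*$ and let $H$ be the group of $(t-2)$-th powers. The product~\eqref{eqn:product} is now
\[
x*y=xy+c\,(x^{2^i}y^{2^j}+x^{2^j}y^{2^i}),
\]
and $f$ is planar if and only if it has no zero divisors. We begin with a symmetric form of a criterion given in~\cite[\S~3]{SchZie}.

\begin{lemma}
\label{lem:criterion}
The function $f$ is planar if and only if $w+w^{-1}\notin c^{-1}H$ for all $w\in U$. In particular, planarity depends only on the coset $cH$.
\end{lemma}
\begin{proof}
For nonzero $x$ and $y$, we have
\[
\frac{x*y}{xy}=1+c\,(\sqrt{xy})^{t-2}(w+w^{-1}),\quad\text{where $w=(\sqrt{x/y})^{2^j-2^i}$}.
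\]
Since $\F_{2^n}^*$ has odd order, $\sqrt{xy}$ and $\sqrt{x/y}$ range independently over $\F_{2^n}^*$.
\end{proof}

Two cases can be dealt with at once.

\begin{proposition}
\label{pro:coprime}
If $e=1$, then $f$ is not planar.
\end{proposition}
\begin{proof}
Suppose that $f$ is planar. Since $U=\F_{2^n}^*$, Lemma~\ref{lem:criterion} shows that $X^2+X/\lambda+1$ has no root in $\F_{2^n}$ for $\lambda\in cH$. Hence $\Tr_n(\lambda)=1$ for all $\lambda\in cH$. As $\abs{H}$ is odd, the sum of the elements of $cH$ has trace $1$ and so is nonzero. This forces $H=\{1\}$, which is impossible because $0<t-2<2^n-1$.
\end{proof}

The case $i=0$ of the next result is due to Scherr and Zieve~\cite[\S~3]{SchZie}.

\begin{proposition}
\label{pro:half}
Let $n=2k$ and $j=i+k$. Then $f$ is planar if and only if $i=0$ and $\Tr_k(c^{2^k+1})=0$.
\end{proposition}
\begin{proof}
Here $U$ has order $2^k+1$ and $\F_{2^n}^*=U\times\F_{2^k}^*$. The nonzero values of $w+w^{-1}$ for $w\in U$ are the inverses of the elements of $\F_{2^k}$ of trace $1$. Since $t=2^i(2^k+1)$, we have $H=U\times H_0$, where $H_0$ is the group of $(2^i-1)$-th powers in $\F_{2^k}^*$. Hence $cH\cap\F_{2^k}=c_0H_0$, where $c_0^2=c^{2^k+1}$. By Lemma~\ref{lem:criterion}, $f$ is planar if and only if $\Tr_k$ vanishes on $c_0H_0$. For $i=0$, this is the stated condition. For $0<i<k$, we have
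\[
\abs{H_0}=\frac{2^k-1}{2^{\gcd(i,k)}-1}>2^{k/2}.
\]
The additive span of $H_0$ is a subfield, so it equals $\F_{2^k}$, and $\Tr_k$ does not vanish on $c_0H_0$.
\end{proof}

We now describe the method for the remaining cases. Intervals always consist of integers. Let $\alpha<\beta$ be the residues in $[0,n)$ of $i-1$ and $j-1$ modulo $n$, and put
\[
\delta=\beta-\alpha,\qquad\gamma=n-\beta,\qquad\theta=2^\alpha+2^\beta-1.
\]
Then $e=\gcd(\delta,n)$, $0<\theta<2^n-1$, and $t-2\equiv2\theta\pmod{2^n-1}$. For a subset $K$ of $[0,n)$, write $\val{K}=\sum_{k\in K}2^k$.

\begin{definition}
A subset $K$ of $[0,n)$ is \emph{admissible} if no two of its elements differ by $\delta$ modulo $n$. A \emph{solution} is an admissible set $K\ne\{0\}$ such that
\[
\theta\val{K}\equiv\theta\pmod{2^n-1}.
\]
\end{definition}

\begin{proposition}
\label{pro:sum}
If $2\delta\ne n$ and $f$ is planar, then $c=\sum_Kc^{\val{K}}$, where the sum is over all solutions $K$. In particular, there is a solution.
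\end{proposition}
\begin{proof}
Let $z\in\F_{2^n}^*$ and $\lambda=cz^{t-2}$. Since $*$ has no zero divisors, the $\F_2$-bilinear form
\[
\Tr_n\big(z^{-2}((zx)*(zy))\big)=\Tr_n\big(xy+\lambda(x^{2^i}y^{2^j}+x^{2^j}y^{2^i})\big)
\]
is nondegenerate. With respect to a basis $b_1,\dots,b_n$ of $\F_{2^n}$ over $\F_2$, its Gram matrix is $V^TCV$. Here $V=(b_\ell^{2^k})_{k,\ell}$, and $C$ is the symmetric matrix indexed by $\Z/n\Z$ that has ones on the diagonal, $\lambda^{2^k}$ in the positions $(k+i,k+j)$ and $(k+j,k+i)$, and zeros elsewhere. These positions are distinct because $2\delta\ne n$. Both $V^TCV$ and the Gram matrix $V^TV$ of $\Tr_n(xy)$ are nonsingular matrices over $\F_2$, so that $\det C=1$.

In the Leibniz expansion of $\det C$, the terms belonging to a permutation and to its inverse are equal, and hence cancel unless the permutation is its own inverse. The remaining nonzero terms correspond to the collections of disjoint pairs $\{k+i,k+j\}$, and so to the admissible sets. Therefore $\det C=\sum\lambda^{2\val{K}}$, the sum being over all admissible $K$. Taking square roots, we get
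\[
\sum_{K\text{ admissible}}c^{\val{K}}z^{2\theta\val{K}}=1\quad\text{for all $z\in\F_{2^n}^*$}.
\]
Multiply by $z^{-2\theta}$ and sum over $z$. The right hand side becomes zero, and on the left only $K=\{0\}$ and the solutions contribute.
\end{proof}

We shall find all solutions in Section~\ref{sec:solutions}, and examine the few resulting exponents in Section~\ref{sec:proof}.

\section{Computation of the solutions}
\label{sec:solutions}

Throughout this section, $\alpha$, $\delta$, $\gamma$ are positive integers with sum $n$ such that $e=\gcd(\delta,n)\ge2$ and $2\delta\ne n$, and $\beta=\alpha+\delta$. Since $e$ divides both $\delta$ and $\alpha+\gamma$, we have $\delta\ge2$ and $\abs{\alpha+\gamma-\delta}\ge2$. The result of this section is the following.

\begin{proposition}
\label{pro:solutions}
Every solution $K$ is listed in Table~\ref{tab:solutions}.
\end{proposition}

\begin{table}[ht]
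\centering
\caption{The solutions.}
\label{tab:solutions}
\small
\begin{tabular}{c|l|l}
\hline
Type & $(\alpha,\delta,\gamma)$ & $K$\\\hline\hline
1 & $(1,\delta,\delta+1)$, $\delta\ge4$ even & $\{\delta+1\}$ and $\{\delta,2\delta+1\}$\\\hline
2 & $(\delta-1,\delta,\delta+1)$, $\delta$ even & $\{\delta+1,\delta+3,\dots,2\delta-1\}\cup\{2\delta+2,2\delta+4,\dots,3\delta-2\}$\\
 & & and $\{\delta,\delta+2,\dots,2\delta-2\}\cup\{2\delta+1,2\delta+3,\dots,3\delta-1\}$\\\hline
3 & $(3p+1,2p+1,3p+2)$, $p\ge1$ & $\{\delta\}\cup[\gamma,\gamma+p)\cup[\gamma+\delta+p,\gamma+2\delta)$\\
4 & $(2,3,7)$ & $\{3,8,10\}$\\
5 & $(3,2,7)$ & $\{2,7,10\}$\\
6 & $(6,2,2)$ & $\{3,4,8\}$\\
7 & $(9,5,6)$ & $\{7,8,11,14,15,17\}$\\
8 & $(9,8,5)$ & $\{6,8,9,13,15,18\}$\\\hline
\end{tabular}
\end{table}

The proposition follows from Lemmas~\ref{lem:small_delta}, \ref{lem:rho_alpha}, \ref{lem:large_gamma}, and~\ref{lem:small_gamma} below.

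\subsection{The shape of a solution}

Fix a solution $K$ and put $s=\abs{K}$. Note that $s\ge1$ and $K\ne\{1\}$, since $\theta\not\equiv0\pmod{2^n-1}$. The \emph{children} of $k\in K$ are the residues in $[0,n)$ of $k+\alpha$ and $k+\beta\equiv k-\gamma$ modulo $n$. As $K$ is admissible, the set $M$ of all children has size $2s$. Each $y\in M$ is a child of a unique element of $K$, its \emph{parent}, which is congruent to $y-\alpha$ or to $y+\gamma$.

Let $\rho=\min(K\cup\{\alpha\})$ and $I=[0,\rho)$. Let $a$ and $b$ be the least nonnegative integers such that $\alpha+a\notin K$ and $\beta+b\notin K$. By admissibility, $b\le\delta$. Finally, put
\[
E=M\setminus(K\cup I),\qquad L=K\setminus M.
\]

\begin{lemma}
\label{lem:shape}
We have $\rho\ge1$, $\beta+b<n$, and $I\subseteq M$. Moreover:
\begin{enumerate}[(i)]
\item If $\rho=\alpha$, then $E=\{\beta+b\}$, $L=[\beta,\beta+b)$, and $s=\rho+1-b$.
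\item If $\rho<\alpha$, then $a<\delta$, $E=\{\alpha+a,\beta+b\}$, $L=\{\rho\}\cup[\alpha,\alpha+a)\cup[\beta,\beta+b)$, and $s=\rho+1-a-b$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\val{M}\equiv\val{K}+\theta\pmod{2^n-1}$. Comparing sizes, we find that either
\begin{equation}
\val{M}=\val{K}+2^\alpha+2^\beta-1   \label{eqn:integer}
\end{equation}
or $\val{M}+2^n=\val{K}+2^\alpha+2^\beta$. In the latter equation, the left hand side has binary weight $2s+1\ge s+2$. The $s+2$ powers of $2$ on the right must then be distinct, so their sum is less than $2^n$, a contradiction. Thus~\eqref{eqn:integer} holds. Since $\val{M}<2^n$, it gives $\beta+b<n$. If $0\in K$, it gives $2s\le s+1$ and so $K=\{0\}$. Hence $\rho\ge1$.

If $\rho=\alpha$, then $\val{M}=(2^\rho-1)+\val{K}+2^\beta$, and otherwise
\[
\val{M}=(2^\rho-1)+\val{K\setminus\{\rho\}}+2^\alpha+2^\beta.
\]
Carrying out the additions and using $s=\abs{M}-\abs{K}$, we obtain all assertions, except possibly when $\rho<\alpha$ and $a\ge\delta$. In that case, $[\alpha,\beta)\subseteq K$ and so $\beta,\beta+1\notin K$. Then $E=\{\beta+1\}$ and $L=\{\rho\}\cup[\alpha,\beta)$, so that $\rho-\delta=s\ge\delta+1$. But the parent of $\beta+1$ is $1$ or $\delta+1$, and both are less than $\rho$.
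\end{proof}

We shall use the following two facts without further mention. First, for each $x\in I$, exactly one of $x+\gamma$ and $x+\gamma+\delta$ belongs to $K$, namely the parent of $x$. Second, the children of an element of $K$ differ by $\delta$ modulo $n$, so at least one of them lies in $I\cup E$.

\subsection{The case $\delta<\rho$}

\begin{lemma}
\label{lem:small_delta}
If $\delta<\rho$, then $K$ is of type 6 or 7.
\end{lemma}
\begin{proof}
The parent of $\beta+b$ is $b$ or $\delta+b$. Since $b\le\delta<\rho$, it is $\delta+b$, whence $\rho\le\delta+b$ and $b\ge1$. By admissibility,
\begin{equation}
K\cap[\alpha,\alpha+b)=\varnothing.   \label{eqn:gap}
\end{equation}
If $\rho=\alpha$, then $\delta+b$ lies in this interval. Hence $\rho<\alpha$ and $a=0$. The child $\rho+\alpha$ of $\rho$ lies in $(\beta,\beta+b]$ and not in $L$. Therefore $\rho=\delta+b$ and $s=\delta+1$. The parent of $\alpha$ is $\alpha+\gamma$.

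The interval $J=[\gamma,\gamma+2\delta)$ contains exactly $\delta$ elements of $K$, so exactly one element of $K$ lies outside $J$. For $0\le x<b$, both $x$ and $x+\delta$ are in $I$, and so
\begin{equation}
x+\gamma\in K\iff x+\gamma+2\delta\in K.   \label{eqn:period}
\end{equation}
Since $\rho\notin M$, we have $\rho+\gamma\notin K$. Hence $b+\gamma\in K$, and so $\gamma\ge\delta$.

Suppose that $\gamma>\rho$. Then $\rho$ is the element of $K$ outside $J$. Thus $\alpha<2\delta$ and, by~\eqref{eqn:period}, $\gamma\notin K$ and $\gamma+\delta\in K$. As $\alpha+\gamma>\beta+b$, the element $\alpha+\gamma$ is not in $L$. Its parent must be $\gamma-\delta$, so that $\gamma-\delta=\rho$. Now $\gamma+\delta=3\delta+b>\beta+b$ is not in $L$ either. However, its possible parents $\gamma+\delta-\alpha\in(\rho,\gamma)$ and $\gamma-\alpha\in(0,\rho)$ are not in $K$, a contradiction.

Hence $\delta\le\gamma\le\rho$, and $\gamma\ne\rho$ because $\alpha+\gamma\in K$ and $\beta+b\notin K$. If $\gamma\le\rho-2$, then $b\ge2$ and $\alpha+\gamma+1\in[\beta,\beta+b)\subseteq K$. This element has the child $\alpha+1$, which by~\eqref{eqn:gap} is not in $K\cup I\cup E$, a contradiction. So $\gamma=\rho-1$. It follows that $\gamma\notin K$ and $\gamma+\delta\in K$. Since $\rho<\gamma+\delta<\beta$, the element $\gamma+\delta$ has a parent. We distinguish two cases.

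\smallskip
\noindent$\bullet$ \emph{$b=1$.} Here $\gamma=\delta$, and $3\delta\notin K$ by~\eqref{eqn:period}. So the parent of $2\delta$ is congruent to $2\delta-\alpha$, which is less than $\rho$. Hence $\alpha>2\delta$ and the parent is $4\delta$. Both $4\delta$ and $\alpha+\gamma$ lie outside $J$, so $\alpha=3\delta$, $K\subseteq J\cup\{4\delta\}$, and $E=\{3\delta,4\delta+1\}$. Exactly one of $\delta+2$ and $2\delta+2$ is in $K$, and it has the child $4\delta+2$ or $\delta+2$, respectively. For $\delta\ge3$, this child is not in $K\cup I\cup E$. Thus $\delta=2$ and $K=\{3,4,8\}$, which is type 6.

\smallskip
\noindent$\bullet$ \emph{$b\ge2$.} As $\gamma+1=\rho\in K$, the element of $K$ outside $J$ is $\gamma+2\delta+1$ by~\eqref{eqn:period}. Both $\alpha+\gamma-1$ and $\alpha+\gamma$ lie in $[\beta,\beta+b)\subseteq K$, so $\alpha<2\delta$. Then $0<\gamma+\delta-\alpha<\rho$, so the parent of $\gamma+\delta$ is $2\gamma+\delta=\gamma+2\delta+b-1$. This forces $b=2$ and $\gamma=\delta+1$. Put $p=\alpha-\delta$, so that $3\le p<\delta$ and
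\[
n=\gamma+2\delta+p,\qquad L=\{\gamma+1,\;\gamma+\delta+p-1,\;\gamma+\delta+p\}.
\]
Let $P=\{x\in[0,\delta):x+\gamma\in K\}$. We know that $1,2\in P$ and $0,p-1,p\notin P$. For $2\le x<\delta$, the residue of $\gamma+2\delta+x+1\equiv x+1-p$ is not in $K$. Hence the only possible parent of $\gamma+x$ is $\gamma+\delta+x+1$, and the only possible parent of $\gamma+\delta+x$ is $\gamma+x-p$. This gives two rules:
\begin{enumerate}[(a)]
\item if $x\in P$ and $2\le x\le\delta-2$, then $x+1\notin P$;
\item if $x\in[2,\delta)$ and $x\notin P\cup\{p-1,p\}$, then $x-p\in P$.
\end{enumerate}
By (a) we have $3\notin P$, and then (b) shows that $3\in\{p-1,p\}$. Since $2\in P$, we get $p=4$. Now $e$ divides $\delta$ and $\alpha+\gamma=2\delta+5$, so $5$ divides $\delta$. If $\delta\ge10$, then (b) gives $7,8\in P$, contradicting (a). Hence $\delta=5$ and $P=\{1,2\}$, which is type 7.
\end{proof}

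\subsection{The case $\delta\ge\rho$ and $\rho=\alpha$}

For the rest of this section, we assume that $\delta\ge\rho$. Partition $I$ into the sets
\[
A=\{x\in I:x+\gamma+\delta\in K\},\qquad B=\{x\in I:x+\gamma\in K\}.
\]
Call an element of $K$ \emph{regular} if it has a child in $I$, and \emph{special} otherwise. Since $\delta\ge\rho$ and $n-\delta>\rho$, no element has two children in $I$. So there are $\rho$ regular elements, and $s-\rho$ special ones, each of which has a child in $E$. The second child of $x+\gamma+\delta$ (for $x\in A$) is $x+\delta$, and that of $x+\gamma$ (for $x\in B$) is $x+\gamma+\alpha$. Let $S$ be the set of special elements and let $S'$ be the set of their children. Writing $(K\cup M)\setminus I$ as a disjoint union in two ways, we get
\begin{equation}
(B+\gamma)\sqcup(A+\gamma+\delta)\sqcup S\sqcup E=(A+\delta)\sqcup(B+\gamma+\alpha)\sqcup S'\sqcup L.   \label{eqn:master}
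\end{equation}

\begin{lemma}
\label{lem:rho_alpha}
If $\rho=\alpha\le\delta$, then $K$ is of type 1, 2, or 4.
\end{lemma}
\begin{proof}
Since $s\ge\rho$, we have $b\le1$. Note also that $\gamma=\delta+1$ and $\alpha=1$ imply that $\delta$ is even, because $e\ge2$.

\smallskip
\noindent$\bullet$ \emph{$b=1$.} Here $S=\varnothing$, $E=\{\beta+1\}$, and $L=\{\beta\}$. By~\eqref{eqn:master}, $\beta+1\in B+\gamma+\alpha$, so $\gamma\le\delta+1$. If $0\in A$, then~\eqref{eqn:master} shows that $\delta\in K$, which is impossible because $\beta\notin M$. So $0\in B$, and $\gamma$ must occur on the right of~\eqref{eqn:master}. This forces $\gamma=\delta+1$. Separating the elements up to $\beta$ from the larger ones in~\eqref{eqn:master}, we obtain
\[
B+1=A\sqcup\{\alpha\},\qquad B=(A+\delta-\alpha)\sqcup\{0\}.
\]
By the first equation, $\alpha$ is odd and $B$ consists of the even elements of $I$. By the second, $\alpha=1$ or $\delta=\alpha+1$. Hence $K$ is the first set of type 1 or 2.

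\smallskip
\noindent$\bullet$ \emph{$b=0$.} The special element is the parent $\delta$ of $\beta$. Its other child $y$ is not in $I$. So either $\delta\ge\gamma+\alpha$ and $y=\delta-\gamma$, or $\delta<\gamma$ and $y=\alpha+2\delta$. Equation~\eqref{eqn:master} becomes
\begin{equation}
(B+\gamma)\sqcup(A+\gamma+\delta)\sqcup\{\delta\}=(A+\delta)\sqcup(B+\gamma+\alpha)\sqcup\{y\}.   \label{eqn:b0}
\end{equation}
If $\delta\ge\gamma+\alpha$, then the elements less than $\delta$ on the left are those of $B+\gamma$, and $y$ is the only element on the right that can be less than $\gamma+\alpha$. Hence $B+\gamma=\{y\}$. Summing the elements on both sides gives $(\alpha-1)\gamma+\delta=\alpha+y$, so $\gamma=1$. Then $\delta-2\in B$ implies $\delta=\alpha+\gamma$, which is excluded.

So $\delta<\gamma$, and $0\in A$ by~\eqref{eqn:b0}. We separate the elements less than $\gamma+\alpha$ from the others. If $y<\gamma+\alpha$, then $\gamma>2\delta$, so $A+\delta$ is disjoint from $B+\gamma$. It follows that $A=\{0\}$ and $B+\gamma=\{y\}$, whence $\alpha=2$, $B=\{1\}$, and $\gamma=2\delta+1$. The remaining elements give $\delta=3$, and we have type 4. If $y\ge\gamma+\alpha$, then
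\[
A=(B+\gamma-\delta)\sqcup\{0\},\qquad A=(B+\alpha-\delta)\sqcup\{\alpha+\delta-\gamma\}.
\]
The first equation shows that $\alpha-1\notin B$. Hence $\alpha-1\in A$, and the second gives $\gamma=\delta+1$. Now the first equation shows that $\alpha$ is odd and that $A$ consists of the even elements of $I$, and the second that $\alpha=1$ or $\delta=\alpha+1$. Hence $K$ is the second set of type 1 or 2.
\end{proof}

\subsection{The case $\delta\ge\rho$ and $\rho<\alpha$}

Now $\rho\in L$, and $s\ge\rho$ gives $a+b\le1$. If $a+b=1$, then $\rho\ge2$ because $K\ne\{1\}$. So $a$ and $b$ are less than $\rho$ in any case, and the parents of $\beta+b$ and $\alpha+a$ are $\delta+b$ and $\alpha+\gamma+a$, respectively. These are distinct because $\abs{\alpha+\gamma-\delta}\ge2$. Both are regular if $a+b=1$, and exactly one is special if $a=b=0$. Put
\[
p=\alpha-\delta,\qquad r=\delta-\gamma.
\]
The second children of $\delta+b$ and $\alpha+\gamma+a$ are congruent to $r+b$ and $p+a$. Therefore:
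\begin{itemize}
\item[--] $\delta+b$ is regular if and only if $r+b\in I$, and then $r+b\in B$;
\item[--] $\alpha+\gamma+a$ is regular if and only if $p+a\in I$, and then $p+a\in A$.
\end{itemize}
Moreover $p\ne0$, since otherwise the child $\rho+\delta$ of $\rho$ would not lie in $K\cup I\cup E$.

\begin{lemma}
\label{lem:large_gamma}
If $\rho\le\delta$, $\rho<\alpha$, and $\rho<\gamma$, then $K$ is of type 3 or 5.
\end{lemma}
\begin{proof}
Regular elements are at least $\gamma$, so $\rho$ is special. Hence $a=b=0$, $\rho=\delta$, $p\in A$, and $1\le p<\delta$. With $y=\alpha+2\delta$, equation~\eqref{eqn:master} becomes
\[
(B+\gamma)\sqcup(A+\gamma+\delta)\sqcup\{\alpha\}=(A+\delta)\sqcup(B+\gamma+\alpha)\sqcup\{y\}.
\]
We separate the elements less than $\gamma+\delta$ from the others. If $y<\gamma+\delta$, then $\gamma>2\delta$, so $A+\delta$ is disjoint from $B+\gamma$. Hence $A=\{p\}$ and $B+\gamma=\{y\}$. This gives $\delta=2$, $p=1$, $B=\{0\}$, and $\gamma=7$, which is type 5. Otherwise, with $h=\gamma-\delta$, we have
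\[
A=(B+h)\sqcup\{p\},\qquad A=(B+p)\sqcup\{\delta+p-h\}.
\]
The second equation shows that $h>p$ and that $\delta-1\notin B$, so $\delta-1\in A$. Since $B+h\subseteq I$, we have $\delta-1\notin B+p$, and so $h=p+1$. The two equations now show that $\min A=p$ and that $x+1\in A$ whenever $x\in A\setminus\{\delta-1\}$. Thus $A=[p,\delta)$ and $B=[0,p)$. As $\abs{A}=\abs{B}+1$, we get $\delta=2p+1$, which is type 3.
\end{proof}

\begin{lemma}
\label{lem:small_gamma}
If $\gamma\le\rho\le\delta$ and $\rho<\alpha$, then $K$ is of type 8.
\end{lemma}
\begin{proof}
Put $w=\rho-\gamma$, so that $0\le w\le r$. Since $\rho=\min K$, we have $[0,w)\subseteq A$ and $w\in B$. There are four cases.

\smallskip
\noindent$\bullet$ \emph{$b=1$.} Here $S=\varnothing$, $E=\{\alpha,\beta+1\}$, $L=\{\rho,\beta\}$, and $p\in A$. As $\delta+1\in K$ and $\alpha\notin K$, we have $p\ge2$. Since $\beta\notin M$, we have $\delta\notin K$, and then $0\notin A$ by~\eqref{eqn:master}. Hence $\rho=\gamma$. The element $\delta+1$ can occur on the right of~\eqref{eqn:master} only in $A+\delta$. So $1\in A$ and $\gamma+\delta+1\in K$. But $\gamma+\delta+1$ exceeds $\rho$ and the elements of $A+\delta$, and it is less than $\beta$ and the elements of $B+\gamma+\alpha$. This contradicts~\eqref{eqn:master}.

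\smallskip
\noindent$\bullet$ \emph{$a=1$.} Here $S=\varnothing$, $E=\{\alpha+1,\beta\}$, $L=\{\rho,\alpha\}$, $r\in B$, and $p+1\in A$. As $\delta\in K$ and $\alpha+1\notin K$, we have $p\ne-1$, so $p\ge1$. Since $\alpha\notin M$, we have $p\notin A$, so $p\ge w$. Then the element $\alpha+\gamma+1$ of $K$ is too large to lie in $A+\delta$, and~\eqref{eqn:master} gives $1\in B$. Hence $w\le1$.

Suppose that $\delta=\rho$. Then $\delta\notin M$, so $0\notin A$ and $\gamma=\rho=\delta$. Now $B+\gamma$ is disjoint from $A+\delta$ and from $B+\gamma+\alpha$, so it is contained in $L$. Thus $B\subseteq\{0,p\}$ and $p=1$. Then $\alpha+\gamma=2\delta+1$, contrary to $e\ge2$.

So $\delta>\rho$, and $\delta\in K$ implies $0\in A$ by~\eqref{eqn:master}. Hence $w=1$, $I=[0,\gamma]$, and $r\ge2$. Since $\gamma+\delta\in K$ and $\alpha+1\notin K$, we have $p+1<\gamma$, and~\eqref{eqn:master} gives $\gamma\in A$. Separating the elements less than $\gamma+\delta$ from the others, we obtain
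\[
B=\big((A\setminus\{p+1,\gamma\})+r\big)\sqcup\{1,r+p\},\qquad A=\big((B\setminus\{r\})+p\big)\sqcup\{0\}.
\]
Let $T=\{0,1,r,p+1\}$, which is a set of four integers less than $r+p$. By these equations, each element of $I\setminus T$ other than $r+p$ is either $x+p$ with $x\in B\setminus T$ or $x+r$ with $x\in A\setminus T$. Hence $I\setminus T$ is an initial segment of the sequence
\[
r+p,\quad r+2p,\quad 2r+2p,\quad 2r+3p,\quad\dots,
\]
and it contains the first two terms. Since $I$ is an interval, we get $r+p=4$, $p=1$, and $\rho=6$. Thus $(\alpha,\delta,\gamma)=(9,8,5)$, $A=\{0,2,5\}$, and $B=\{1,3,4\}$, which is type 8.

\smallskip
\noindent$\bullet$ \emph{$a=b=0$ and $S=\{\delta\}$.} Here $r\ge\rho$, $p\in A$, $p\ge1$, and $S'=\{\beta,r\}$. We have $r\ne\alpha$ because $\delta\ne\alpha+\gamma$. The elements less than $\delta$ on the right of~\eqref{eqn:master} are $\rho$ and $r$, so $B+\gamma=\{\rho,r\}$. What remains of~\eqref{eqn:master} is
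\[
(A+\gamma)\sqcup\{0,p\}=A\sqcup(B+p+\gamma).
\]
It follows that $0\in A$, that each element of $A$ is congruent to $0$ or $p$ modulo $\gamma$, and that $B+p\subseteq A$. Hence $[w,\rho)$ contains the four elements of $B\sqcup(B+p)$, so $\gamma\ge4$. As $p\in A$ and $0\notin B$, we also have $p+\gamma\in A$, so $p<w$. Since $[0,w)\subseteq A$, this forces $w=2$ and $p=1$. But then $w+p=3$ belongs to $A$ and is not congruent to $0$ or $1$ modulo $\gamma$, a contradiction.

\smallskip
\noindent$\bullet$ \emph{$a=b=0$ and $S=\{\alpha+\gamma\}$.} Here $r\in B$, and either $p<0$ or $p\ge\rho$.

Suppose that $p<0$, so that $\rho<\alpha<\delta<\gamma+\rho$ and $S'=\{\alpha,2\alpha+\gamma\}$. By~\eqref{eqn:master}, $K$ has no element in $(\rho,\delta)$. In particular, $w+1\in A$, and so $\delta+\rho+1\in K$. This element is not in $L$, so it has a parent. The first candidate $\delta+\rho+1-\alpha$ lies in $(\rho,\delta]$, and it cannot be $\delta$ because $\beta\notin K$. The second candidate $\gamma+\delta+\rho+1$ is at most $n$, whereas $K\subseteq[\rho,\gamma+\delta+\rho)$. This is a contradiction.

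Suppose that $p\ge\rho$, so that $S'=\{\alpha,p\}$. Comparing the elements that are at least $\gamma+\alpha$ in~\eqref{eqn:master}, we get $B+\gamma+\alpha=\{\alpha+\gamma,\beta\}$. So $B=\{0,r\}$ with $r\ne0$, and $\rho=\gamma$. The element $\delta=r+\gamma$ can occur on the right of~\eqref{eqn:master} only as $p$. What remains of~\eqref{eqn:master} is $A+\gamma=A$, so $A$ is empty. Hence $\gamma=\rho=2$, $r=1$, and $(\alpha,\delta,\gamma)=(6,3,2)$, contrary to $e\ge2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:monomials}}
\label{sec:proof}

The monomials in Table~\ref{tab:monomials} are planar. This is clear for the first row and follows from Proposition~\ref{pro:half} for the second. For the third row, Scherr and Zieve~\cite[Theorem~1.1]{SchZie} proved that, if $Q=4^k$ and $c\in\F_{Q^3}^*$ is a $(Q-1)$-th power but not a $3(Q-1)$-th power, then $x\mapsto cx^{Q^2+Q}$ is planar on $\F_{Q^3}$. This condition on $c$ says that $c^{(Q^2+Q+1)/3}$ has order $3$.

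Conversely, let $f(x)=cx^t$ be planar, where $t$ is not a power of $2$. By Theorem~\ref{thm:quadratic}, we have $t=2^i+2^j$ with $0\le i<j<n$, and we use the notation of Section~\ref{sec:monomials}. By Propositions~\ref{pro:coprime} and~\ref{pro:half}, we may assume that $e\ge2$ and $2\delta\ne n$. If $\alpha=0$, then $\theta$ is a power of $2$ and $H=\F_{2^n}^*$, contrary to Lemma~\ref{lem:criterion}. So $\alpha\ge1$, and Propositions~\ref{pro:sum} and~\ref{pro:solutions} show that $(\alpha,\delta,\gamma)$ appears in Table~\ref{tab:solutions}. The following three propositions complete the proof.

\begin{proposition}
If $(\alpha,\delta,\gamma)$ is of type 1, then $f$ is not planar.
\end{proposition}
\begin{proof}
We have $n=2k$, where $k=\delta+1\ge5$ is odd, $e=2$, and $\theta=2^k+1$. So $H=\F_{2^k}^*$, and $U$ is the group of cubes, which contains $H$. The elements $v\in U$ with $v^{2^k+1}=1$ form a group of order $(2^k+1)/3>3$, and they lie in distinct cosets of $H$. Hence we can choose such a $v\ne1$ for which $c^{-1}\notin vH\cup v^{-1}H$. Since $v$ and $v^{-1}$ form a basis of $\F_{2^n}$ over $\F_{2^k}$, we have $c^{-1}=xv+yv^{-1}$ with $x,y\in H$. Then $w=v\sqrt{x/y}$ lies in $U$ and
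\[
w+w^{-1}=c^{-1}/\sqrt{xy}\in c^{-1}H.
\]
Now apply Lemma~\ref{lem:criterion}.
\end{proof}

\begin{proposition}
If $(\alpha,\delta,\gamma)$ is of type 2 and $f$ is planar, then $(t,n,c)$ is as in the last row of Table~\ref{tab:monomials}.
\end{proposition}
\begin{proof}
Put $Q=2^\delta$ and $m=(Q^2+Q+1)/3$. Then $Q$ is a power of $4$, $2^n=Q^3$, and $t=Q^2+Q$. The two sets $K_1$ and $K_2$ of type 2 are admissible, since the elements of each are distinct modulo $\delta$. Summing geometric series, we find that
\[
\val{K_1}=1+(Q-3)m,\qquad\val{K_2}=1+(2Q-3)m.
\]
As $t-2=(Q-1)(Q+2)$ is divisible by $3(Q-1)$, both sets are solutions. With $\zeta=c^m$, Proposition~\ref{pro:sum} gives $\zeta^3+\zeta^Q+\zeta^{2Q}=0$. The element $\eta=\zeta^{Q-1}$ satisfies $\eta^3=1$, and multiplying the equation by $\eta^2/\zeta$ we get
\[
(\eta\zeta)^2+\eta\zeta+1=0.
\]
Hence $\eta\zeta=\zeta^Q$ has order $3$, and so has $\zeta$.
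\end{proof}

\begin{proposition}
If $(\alpha,\delta,\gamma)$ is of one of the types 3 to 8, then $f$ is not planar.
\end{proposition}
\begin{proof}
Let $K$ be the unique set listed for $(\alpha,\delta,\gamma)$. Put $d=\gcd(\theta,2^n-1)$ and $m=(2^n-1)/d$, so that $H$ has order $m$. Then $\val{K}=1+hm$, with the values given in Table~\ref{tab:data}. The table also gives a divisor $n'\ge3$ of $n$ that is coprime to $\delta$.

\begin{table}[ht]
\centering
\caption{Data for types 3 to 8, where $u=2^p$.}
\label{tab:data}
\small
\begin{tabular}{c|c|c|c|c|c|c}
\hline
Type & $n$ & $\theta$ & $d$ & $m$ & $h$ & $n'$\\\hline\hline
3 & $8p+4$ & $4u^5+2u^3-1$ & $2u^2+2u+1$ & $(4u^4-1)(2u^2-2u+1)$ & $2u+1$ & $4$\\
4 & $12$ & $35$ & $35$ & $117$ & $11$ & $4$\\
5 & $12$ & $39$ & $39$ & $105$ & $11$ & $3$\\
6 & $10$ & $319$ & $11$ & $93$ & $3$ & $5$\\
7 & $20$ & $16895$ & $155$ & $6765$ & $27$ & $4$\\
8 & $22$ & $131583$ & $69$ & $60787$ & $5$ & $11$\\\hline
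\end{tabular}
\end{table}

To verify the first row, note that
\[
2^n-1=(2u^2-1)(2u^2+1)(2u^2-2u+1)(2u^2+2u+1),
\]
and that $\theta$ is congruent to $2u-1$, $-1$, $-2$, and $0$ modulo these four factors. Since $2u-1=2^{p+1}-1$ is coprime to $2u^2-1=2^{2p+1}-1$, the value of $d$ follows. Furthermore,
\[
\val{K}=16u^7-8u^6+4u^4-4u^3+2u^2=1+(2u+1)m.
\]

Suppose that $f$ is planar. Proposition~\ref{pro:sum} gives $c^{hm}=1$. In each row, $h$ is coprime to $d$, so $c^m=1$ and $c\in H$. By Lemma~\ref{lem:criterion}, $x\mapsto x^t$ is planar on $\F_{2^n}$, and hence on the subfield $\F_{2^{n'}}$. There it equals $x\mapsto x^{2^{i'}+2^{j'}}$, where $i'$ and $j'$ are the residues of $i$ and $j$ modulo $n'$. Since $j'-i'\equiv\pm\delta$ is coprime to $n'$, this contradicts Proposition~\ref{pro:coprime}.
\end{proof}

\section{Final remarks}

Abdukhalikov~\cite{Abd} showed that every commutative semifield of order $2^n$ arises, up to isotopy, from a quadratic planar function. By Theorem~\ref{thm:quadratic}, the classification of all planar functions in characteristic two is therefore the same problem as the classification of commutative semifields of even order.

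Theorem~\ref{thm:monomials} replaces the bound $2^{n/4}$ of~\cite{MulZie} by the best possible one: a planar exponent $t\le2^{n/2}$ of $\F_{2^n}$ is a power of $2$. We do not know whether the bound of~\cite{BarSch} for general polynomials can also be raised to $2^{n/2}$. By Theorem~\ref{thm:quadratic}, it would be enough to consider quadratic functions.

\end{document}
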